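\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ah}{a_{\rm hom}}
\newcommand{\id}{{\rm id}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent{\sc #1}}

\begin{document}

\title[Representative volumes beyond central limit scaling]{Fluctuations in the Representative Volume Element method: cells that beat the central limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Representative Volume Element (RVE) method approximates the homogenized coefficient of a random medium by that of a periodic cell of side $L$. If the cell is drawn from the periodized ensemble, the bias is of order $L^{-d}$, but the total error has the central limit order $L^{-d/2}$. We show that a better choice of the cell doubles this exponent.

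For every microstructure that is a finite-range function of independent noise, we construct one sequence of periodic realizations whose error is $O(L^{-d+\eps})$ for all materials at once, that is, for every assignment of conductivities to the phases and at every contrast. The exponent $d$ is optimal.

Under a bounded variation condition, we also give an explicit way to draw the cell. It is as cheap as independent sampling, it does not depend on the material, and its error is $O(L^{-d/2-\gamma})$ with $\gamma>0$ at every contrast.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

\subsection{The RVE method}
Let $d\ge2$. We consider symmetric coefficient fields $a$ with
\begin{equation}\label{ell}
\lambda\,\id\le a(x)\le\id .
\end{equation}
Suppose that $a$ is $L$-periodic, and let $e$ be a unit vector. The field $E=e+\nabla\phi$, with $\phi$ periodic, and the matrix $\bar a$ are defined by
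\begin{equation}\label{cell}
\nabla\cdot aE=0,\qquad \bar ae=\fint_{[0,L)^d}aE .
\end{equation}
For a stationary and ergodic ensemble $\la\cdot\ra$, the same equations define the homogenized coefficient $\ah$, now with $\nabla\phi$ stationary and centered and with an expectation in the second formula \cite[Chapter 7]{JKO}. The RVE method picks a periodic field that resembles a realization of $\la\cdot\ra$ and returns $\bar a$ in place of $\ah$. Its cost is governed by the volume $L^d$.

\subsection{Fluctuations and bias}
The usual choice is a sample of a periodized ensemble $\la\cdot\ra_L$. Its bias $\la\bar a\ra_L-\ah$ is of order $L^{-d}$. This is known up to logarithms for independent conductances \cite{GNO} and for a finite range of dependence \cite{Fischer}. Clozeau, Josien, Otto and Xu \cite{CJOX} obtained the sharp order and the leading term for Gaussian ensembles.

A single cell does not benefit from this rate, because $\bar a$ fluctuates at the order $L^{-d/2}$ \cite{GO,GNO}. When the ensemble is unknown and one can only read a realization, no method does better \cite[Proposition 1.1]{Mourrat}.

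\subsection{Choosing the cell}
When the ensemble is known, one may try to choose a cell that is more typical than a random one. This goes back to Hill's notion of a representative volume \cite{Hill}. It is common practice for alloys (special quasirandom structures \cite{Zunger}) and in mechanics (statistically similar volume elements \cite{SBB}). The point is to fix the geometry once and to use it for many materials.

Le Bris, Legoll and Minvielle \cite{LLM} brought the idea to stochastic homogenization, by selecting samples for which a few statistics, such as the volume fraction, are nearly exact. Fischer \cite{Fischer} analyzed this rule at arbitrary contrast: it removes the part of the variance that the chosen statistics explain. Like the other variance reduction methods surveyed in \cite{BLL}, it lowers the prefactor of $L^{-d/2}$. To our knowledge, no choice of cell was known to improve the exponent. We address two questions.
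\begin{itemize}
\item How accurate can a cell of side $L$ be, if it is fixed before the material is known?
\item Can the exponent $d/2$ be improved without any additional computation?
\end{itemize}

\subsection{Assumptions and formulation of the results}
As in \cite{CJOX}, we write $a=A(g)$, where the random field $g$ is the geometry and the map $A$ is the material.

\begin{assumption}\label{A1}
The noise $\omega=(\omega_z)_{z\in\Z^d}$ is i.i.d.\ with values in a standard Borel space $\mathcal S$. The field $g(x,\omega)\in[0,1]^k$ is jointly measurable and satisfies $g(x+z,\omega)=g(x,\omega_{\cdot+z})$ for $z\in\Z^d$. For some $\rho>\sqrt d$, the value $g(x,\omega)$ depends only on the $\omega_z$ with $x\in B_\rho(z)$.
\end{assumption}

This covers random checkerboards, Poisson inclusions of bounded size, and functions of a white noise convolved with a compactly supported kernel.

A \emph{material} is a Lipschitz map $A$ from $[0,1]^k$ to the symmetric positive definite matrices. Multiplying it by a constant, we may assume (\ref{ell}) for some $\lambda>0$. Let $\T_L=(\Z/L\Z)^d$, and let $\Omega_L=\mathcal S^{\T_L}$ be the set of $L$-periodic noise configurations. The periodized ensemble $\la\cdot\ra_L$ is the product measure on $\Omega_L$. Every $\omega\in\Omega_L$ gives a periodic geometry $g(\cdot,\omega)$, and thus a matrix $\bar a(\omega;A)$ for every material.

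\begin{theorem}\label{T1}
Let Assumption \ref{A1} hold and let $\eps>0$. There are an integer $m=m(d,k,\eps)$ and configurations $\omega^L\in\Omega_L$, $L\in\mathbb N$, with the following property. For every $\lambda>0$ and all sufficiently large $L$,
\begin{equation}\label{main}
\sup_{A\in\M_\lambda}|\bar a(\omega^L;A)-\ah(A)|\le L^{-d+\eps},
\end{equation}
where $\M_\lambda:=\{A:\ \lambda\,\id\le A\le\id,\ \|A\|_{C^m}\le\lambda^{-1}\}$.
\end{theorem}

The configurations do not depend on $\lambda$, so the same cells have error $O(L^{-d+\eps})$ for every smooth material. If $g$ takes finitely many values, this means every choice of conductivity tensors for the phases. For an accuracy $\delta$, the required volume drops from $\delta^{-2}$ to almost $\delta^{-1}$. No further gain is possible in general.

\begin{proposition}\label{P:low}
Let $g$ be the checkerboard that takes the value $1$ with probability $p$ and $0$ otherwise, and let $A_t=(1-tg)\id$. For $L\ge2$ and every $\omega\in\Omega_L$,
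\[
\sup_{|t|\le1/2}|\bar a(\omega;A_t)-\ah(A_t)|\ge\frac{{\rm dist}(pL^d,\Z)}{C(d)\,L^{d}\ln L}-4L^{-2d}.
\]
\end{proposition}

For every $p\in(0,1)$, the distance in the numerator stays away from zero along a sequence of $L$. For irrational $p$ this follows from Weyl's equidistribution theorem.

The construction behind Theorem \ref{T1} solves many auxiliary cell problems. Our second result needs none, but asks for some regularity.

\begin{assumption}\label{A2}
Each $\omega_z$ is uniformly distributed on $[0,1)^{k'}$. The field $g(x,\omega)$ has bounded variation in each real coordinate of $\omega$, uniformly in $x$ and in the other coordinates.
\end{assumption}

Examples are checkerboards with any law on $[0,1]$, randomly displaced balls with bounded random radii, and monotone functions of a finite Gaussian moving average.

Let $L$ be a power of two, and let $\ell$ be the power of two with $L^{2/5}\le\ell<2L^{2/5}$. Cut the cell into $(L/\ell)^d=:2^n$ blocks of side $\ell$. Label the blocks by $y\in\{0,\dots,L/\ell-1\}^d$, and let $y^1,\dots,y^n\in\{0,1\}$ be the binary digits of the coordinates of $y$. Draw $n+1$ independent samples $\xi^0,\dots,\xi^n$ of the small ensemble $\la\cdot\ra_\ell$, and set
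\begin{equation}\label{xor}
\omega_{z+\ell y}:=\xi^0_z\oplus y^1\xi^1_z\oplus\dots\oplus y^n\xi^n_z,\qquad z\in\{0,\dots,\ell-1\}^d.
\end{equation}
Here $\oplus$ is the digitwise addition modulo $2$ of binary expansions. We call the resulting ensemble $\la\cdot\ra_L^\oplus$. In every cube of side $\ell$, its noise is exactly i.i.d.

\begin{theorem}\label{T2}
Let Assumptions \ref{A1} and \ref{A2} hold. For every material there are $\gamma>0$ and $C<\infty$ such that
\[
\big\la|\bar a-\ah|\big\ra^\oplus_L\le CL^{-\frac d2-\gamma}.
\]
\end{theorem}

The exponent $\gamma$ that we obtain is small and depends on the contrast. We do not know whether a rule as cheap as (\ref{xor}) can reach the rate of Theorem \ref{T1}.

\section{Theorems \ref{T1} and \ref{T2}: main ideas}

\subsection{Distant sites decouple}
Fix a unit vector $e$ and write $F:=e\cdot\bar ae\in[0,1]$. By polarization, it is enough to study $F$. Changing the noise at one site changes $F$ by about $L^{-d}$. The mixed effect of two sites $z,z'$ is smaller by the factor $|z-z'|^{-d}$, the decay of the mixed derivative of the Green function. In \cite{CJOX}, this decay controls the correlation between a point and its periodic images, and thereby the bias. We use it to introduce further correlations between distant sites, designed to cancel the fluctuations.

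We need this decay for configurations that are not drawn from $\la\cdot\ra_L$. We therefore derive it from a condition that involves only cubes of side $\ln L$.

\subsection{Freezing the noise}
Consider $H$ materials, and the expectations of the corresponding $F$ under a product measure on $\Omega_L$. For $\la\cdot\ra_L$, they are correct up to the bias. We deform the product measure until it is a Dirac mass. Given $H+1$ sites that are still random, there is a way of changing their marginals that preserves all $H$ expectations to first order. This is the rounding step of Beck and Fiala \cite{BF}, known in survey sampling as the cube method \cite{DT}.

Since $F$ is not linear, each step makes a second-order error. If $N$ sites are still random, we can choose the $H+1$ sites at mutual distance $(N/H)^{1/d}$. Up to powers of $H$, the error is then $L^{-d}/N$, and the sum over $N$ is $L^{-d}\ln L$. Analytic dependence on $A$ shows that a small power of $L$ materials controls all the others.

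\subsection{Summability of Walsh coefficients}
The average of a nonconstant Walsh function over the $2^n$ blocks in (\ref{xor}) vanishes, except on an event of probability $2^{-n}$. In mean square this is no better than independent sampling. However, if the Walsh coefficients of a function are $p$-summable with $p<2$, its mean absolute error is $O(2^{-n/p})$. This mechanism is familiar from quasi-Monte Carlo integration \cite{DKS}.

For parametric equations, such summability is usually deduced from a decay of the influence of successive variables \cite{CDS}. In a stationary medium all variables play the same role. We obtain it instead by running the interpolation argument for Meyers' estimate \cite{Meyers} on the Walsh coefficients.

\section{Structure of the proof}

We write $|z-z'|$ for the distance on $\T_L$ in the maximum norm, and $r_0:=\lceil\ln L\rceil$. A set $Z\subset\T_L$ is \emph{sparse} if its sites have mutual distance at least $2r_0$. A law on $\Omega_L$ is \emph{locally exact} if it agrees with $\la\cdot\ra_L$ on every cube of side $2r_0$.

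Given new values $x_z\in\mathcal S$, the difference $D_zF$ is the change of $F$ when $\omega_z$ is replaced by $x_z$. We set $D_S:=\prod_{z\in S}D_z$.

Throughout, $\M$ is a set of materials that satisfy (\ref{ell}) and that is precompact in $C^0$, and $\eps>0$ is small. Constants $C$ may depend on the ensemble, on $\M$ and on $\eps$, and $L$ is large in terms of these.

\subsection{Influence of distant sites}

\begin{proposition}\label{P:infl}
There is a function $\N$ on $\Omega_L$ with the following properties. It is a sum of $L^d$ indicator functions, each depending only on the sites in a cube of side $2r_0$. Its expectation under any locally exact law is at most $\exp(-\frac1C\ln^2L)$.

Moreover, let $\N(\omega)=0$, let $Z$ be sparse, let $\omega'$ agree with $\omega$ outside of $Z$, and let $a=A(g(\cdot,\omega'))$ with $A\in\M$. Then:

i) For all $z\in\T_L$ and $\rho\le R\le L$, and every $u$ that is $a$-harmonic in $B_R(z)$,
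\begin{equation}\label{reg}
\int_{B_\rho(z)}|\nabla u|^2\le L^\eps\fint_{B_R(z)}|\nabla u|^2,\qquad\int_{B_\rho(z)}|E|^2\le L^\eps .
\end{equation}

ii) For $j\le3$, distinct $z_1,\dots,z_j\in Z$ and any new values,
\begin{equation}\label{infl}
|D_{z_1}\cdots D_{z_j}F(\omega')|\le L^{-d+\eps}\sum_{\pi}\prod_{i=1}^{j-1}|z_{\pi(i)}-z_{\pi(i+1)}|^{-d},
\end{equation}
where $\pi$ runs over the permutations of $\{1,\dots,j\}$.
\end{proposition}

\subsection{Comparison of ensembles}
Let $\ell\ge2r_0$ divide $L$. A \emph{class} is a coset of $\ell\Z^d$ in $\T_L$. There are $\ell^d$ classes, and each is sparse.

\begin{lemma}\label{L:comp}
Let $j\in\{2,3\}$ and $A\in\M$.

i) Let $\N(\omega)=0$, and let $\omega^x$ arise from $\omega$ by inserting new values on a class $Z$. Then
\begin{equation}\label{taylor}
\Big|F(\omega^x)-\sum_{S\subset Z,\,|S|<j}D_SF(\omega)\Big|\le L^{2\eps}\ell^{-dj}.
\end{equation}

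ii) Consider a law on $\Omega_L$ with independent classes, under which any $j-1$ sites are distributed as under $\la\cdot\ra_L$. Then the expectation of $F$ differs from $\la F\ra_L$ by at most $CL^{2\eps}\ell^{-d(j-1)}$.
\end{lemma}

In particular, we recover the known bias estimate, with a small loss.

\begin{corollary}\label{C:bias}
We have $\sup_{A\in\M}|\la\bar a\ra_L-\ah|\le CL^{-d+2\eps}$.
\end{corollary}

\subsection{Balancing finitely many materials}

\begin{proposition}\label{P:bal}
Let $H\le L$, and let $F_1,\dots,F_H$ be functions of the form $F$, for materials in $\M$ and unit vectors. There is $\omega\in\Omega_L$ with
\[
\max_h|F_h(\omega)-\la F_h\ra_L|\le CH^4L^{-d+2\eps}.
\]
If $\mathcal S$ is finite, a randomized procedure finds such an $\omega$ with probability at least $\frac12$, from polynomially many (in $L$) evaluations of the $F_h$.
\end{proposition}

The next lemma is in the spirit of \cite{CD}.

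\begin{lemma}\label{L:few}
Let $\M=\M_\lambda$ with $m\ge2$. There are $H_0\le(\ln L)^CL^{C_0/m}$ materials $A_i\in\M_\lambda$, where $C_0=C_0(d,k)$, such that for all $\omega\in\Omega_L$ and all $e$,
\[
\sup_{A\in\M_\lambda}|F(\omega;A)-\la F(\cdot;A)\ra_L|\le CH_0\Big(L^{-d}+\max_i|F(\omega;A_i)-\la F(\cdot;A_i)\ra_L|\Big).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $m\ge\max\{2,C_0/\eps\}$ and fix $\lambda$. Apply Proposition \ref{P:bal} to the materials $A_i$ and to the vectors $e_j$ and $(e_j+e_{j'})/\sqrt2$. Then $H\le d^2H_0\le L^{2\eps}$. By Lemma \ref{L:few} and Corollary \ref{C:bias}, the resulting configuration satisfies
\[
\sup_{A\in\M_\lambda}|\bar a-\ah|\le CH^5L^{-d+2\eps}\le L^{-d+13\eps}\qquad\text{for }L\ge L_0(\lambda).
\]
We may assume that $L_0(1/j)$ increases strictly with $j$. For $L_0(1/j)\le L<L_0(1/(j+1))$, let $\omega^L$ be the configuration obtained for $\lambda=1/j$. Since $\M_\lambda$ grows as $\lambda$ decreases, (\ref{main}) follows after renaming $\eps$.
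\end{proof}

\subsection{The explicit ensemble}
We now add Assumption \ref{A2}, and let $\M$ consist of one material. A Walsh function $\chi$ is a finite product of signs $(-1)^{\rm digit}$ of binary digits of the noise. These functions form an orthonormal basis, and $\chi(\omega\oplus\omega')=\chi(\omega)\chi(\omega')$.

\begin{proposition}\label{P:walsh}
There are $p\in(1,2)$ and $C<\infty$ such that, on the cell of side $r$ and for all large $r$,
\[
\sum_\chi|\la F\chi\ra_r|^p\le C .
\]
\end{proposition}

Let $r\le\ell$ be a power of two, and tile the cell by cubes $Q$ of side $r$. Let $F_Q$ be the value of $F$ for the $r$-periodic extension of $\omega|_Q$, and let $F_{\rm loc}$ be the average of the $F_Q$. This splitting is only used in the analysis.

\begin{proposition}\label{P:rem}
There is $\alpha>0$ such that for any fixed $\eta,\eps>0$ and $L^\eta\le r\le\ell$, the variance of $F-F_{\rm loc}$ under $\la\cdot\ra^\oplus_L$ is at most $CL^\eps(L^{-d}r^{-\alpha}+\ell^{-3d})$.
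\end{proposition}

\begin{proof}[Proof of Theorem \ref{T2}]
Under $\la\cdot\ra_L^\oplus$ the classes are independent, and the sites of a class are pairwise independent and uniform. By Lemma \ref{L:comp} with $j=3$ and Corollary \ref{C:bias}, the bias is at most $CL^{2\eps}\ell^{-2d}\le CL^{-4d/5+2\eps}$.

Next we estimate $X:=F_{\rm loc}-\la F_{\rm loc}\ra^\oplus_L$. Each $\omega|_Q$ has the law $\la\cdot\ra_r$, so we may expand $F_Q$ into Walsh functions, with coefficients $c_\chi:=\la F\chi\ra_r$. Let $Q_0$ run over the $N_0=(\ell/r)^d$ cubes of the first block. Averaging over $y$ in (\ref{xor}) gives
\[
X=\frac1{N_0}\sum_{Q_0}\sum_{\chi\ne1}c_\chi\,\chi(\xi^0|_{Q_0})\,I_{Q_0,\chi},\qquad I_{Q_0,\chi}:=\prod_{j=1}^n\frac{1+\chi(\xi^j|_{Q_0})}2 .
\]
Each $I_{Q_0,\chi}$ is the indicator of an event of probability $2^{-n}$. The variables $\chi(\xi^0|_{Q_0})$ are orthonormal. Averaging first over $\xi^0$, and using that $t\mapsto t^{p/2}$ is concave and subadditive, we get
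\[
\la|X|^p\ra^\oplus_L\le N_0^{-p}\Big\la\Big(\sum_{Q_0}\sum_{\chi\ne1}c_\chi^2I_{Q_0,\chi}\Big)^{p/2}\Big\ra^\oplus_L\le N_0^{1-p}2^{-n}\sum_\chi|c_\chi|^p .
\]
Since $\ell^d\sim L^{2d/5}$ and $2^n\sim L^{3d/5}$, Proposition \ref{P:walsh} yields
\[
\la|X|\ra_L^\oplus\le Cr^{d/2}L^{-d/2-\gamma_0},\qquad\gamma_0:=\tfrac d5\big(\tfrac1p-\tfrac12\big)>0 .
\]
We choose $r\sim L^{\gamma_0/d}$. Adding the bias, this bound and Proposition \ref{P:rem}, we find
\[
\la|F-e\cdot\ah e|\ra_L^\oplus\le CL^{-d/2-\gamma_0/2}+CL^{2\eps}\big(L^{-d/2-\alpha\gamma_0/(2d)}+L^{-3d/5}\big).
\]
For small $\eps$ this is the claim.
\end{proof}

\section{Proofs}

We use two standard formulas. First, let $b:=\id-a$, and let $\Pi$ be the orthogonal projection onto gradients of periodic functions. Then (\ref{cell}) reads $E=e+\Pi bE$, so that
\begin{equation}\label{neu}
F=1-\sum_{n\ge0}\fint e\cdot b(\Pi b)^ne .
\end{equation}
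The same series represents $e\cdot\ah e$, with the projection onto stationary gradients. Second, two periodic media $a,a'$ satisfy
\begin{equation}\label{diff}
F'-F=\fint E\cdot(a'-a)E'.
\end{equation}

\subsection{Proof of Proposition \ref{P:infl}: Regularity from a single scale}
We combine the compactness method of Avellaneda and Lin \cite{AL} with concentration on the scale $r_0$. For the large-scale regularity theory of random media, see \cite{AS,AKM}. It suffices to prove the estimates with $L^\eps$ replaced by $L^{c\eps}$ for an absolute constant $c$.

\step{Step 1. Local approximate correctors.} Call a stationary random field \emph{local} if it is $C^1$ in $x$, is bounded together with its gradient by a deterministic constant, and depends only on the sites within a fixed distance of $x$.

Fix a material and $\delta>0$. In the $L^2$-space of stationary fields, the whole-space corrector gradient $\nabla\phi_i$ is a limit of gradients of stationary functions. The centered solenoidal field $a(e_i+\nabla\phi_i)-\ah e_i$ is a limit of divergences of stationary skew-symmetric fields \cite[Chapter 7]{JKO}. We may take these potentials to be local, by approximating them with bounded functions of finitely many sites and mollifying in $x$. Hence there are local $\varphi_i$ and local skew-symmetric $\sigma_i$ such that
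\begin{equation}\label{res}
h_i:=a(e_i+\nabla\varphi_i)-\ah e_i-\nabla\cdot\sigma_i\qquad\text{satisfies}\qquad\Big\la\int_{[0,1)^d}|h|^2\Big\ra\le\delta^2 .
\end{equation}
These fields are also defined for periodic $\omega$. The energy estimate gives $|\bar a-\ah|^2\le C(d,\lambda)\fint|h|^2$. Since $\delta$ is arbitrary, we note in passing that
\begin{equation}\label{qual}
\lim_{L\uparrow\infty}\la\bar a\ra_L=\ah .
\end{equation}

Cover the closure of $\M$ by finitely many $C^0$-balls, where the ball around a material has radius $\delta/(1+\sup|\nabla\varphi|)$. We call the centers reference materials. Let $\N$ count the cubes $y+[0,r_0)^d$, $y\in\T_L$, on which $\fint|h|^2>2\delta^2$ for some reference material.

Each such average depends only on the sites in a cube of side $2r_0$, and one site changes it by at most $Cr_0^{-d}$. By the bounded differences inequality, the expectation of $\N$ under a locally exact law is at most $CL^d\exp(-r_0^d/C)$. Since $d\ge2$, this is the claimed bound.

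\step{Step 2. One-step estimate.} There is $C_1=C_1(d,\lambda)$ such that for every $\theta\in(0,\frac14)$ there is $\delta_0>0$ with the following property. Let $a$ and a constant matrix $a_0$ be symmetric and satisfy (\ref{ell}). Suppose that for some functions $\varphi_i$ and skew-symmetric $\sigma_i$,
\[
\frac1R\sup_{B_R}|(\varphi,\sigma)|\le\delta_0,\qquad\fint_{B_R}|a(e_i+\nabla\varphi_i)-a_0e_i-\nabla\cdot\sigma_i|^2\le\delta_0^2 .
\]
Then every $u$ that is $a$-harmonic in $B_R$ satisfies
\begin{equation}\label{one}
\fint_{B_{\theta R}}|\nabla u|^2\le C_1\fint_{B_R}|\nabla u|^2 .
\end{equation}

Indeed, rescale to $R=1$ and take a sequence of counterexamples with $\delta_0\to0$, $\fint_{B_1}|\nabla u_n|^2=1$ and $\fint_{B_1}u_n=0$. Along a subsequence, the constant matrices converge to some $a_0$, $u_n\to u$ in $L^2$, and $a_n\nabla u_n\rightharpoonup q$.

The functions $v_n=x_i+\varphi_{n,i}$ tend to $x_i$, and $\nabla\cdot a_n\nabla v_n\to0$ in $H^{-1}$. By Caccioppoli's inequality they are bounded in $H^1_{\rm loc}$, and $a_n\nabla v_n\rightharpoonup a_0e_i$. The div-curl lemma \cite{Tartar}, applied in both ways to $\nabla v_n\cdot a_n\nabla u_n$, gives $q=a_0\nabla u$. So $u$ is $a_0$-harmonic. Using Caccioppoli's inequality once more,
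\[
\limsup_n\fint_{B_\theta}|\nabla u_n|^2\le\frac{C(d,\lambda)}{\theta^2}\fint_{B_{2\theta}}|u-u(0)|^2\le C'(d,\lambda).
\]
This is a contradiction if $C_1>C'(d,\lambda)$.

\step{Step 3. Iteration.} Choose $\theta$ with $C_1\le\theta^{-\eps}$, then $\delta_0$, and then $\delta\ll\delta_0$. Let $\N(\omega)=0$, let $Z$ be sparse and let $A\in\M$. Call a periodic field $a$ \emph{admissible} if it is symmetric, satisfies (\ref{ell}), and equals $A(g(\cdot,\omega))$ outside of the balls $B_\rho(z)$, $z\in Z$.

Take $\varphi$, $\sigma$ and $a_0$ from a reference material whose ball contains $A$, evaluated at $\omega$. On a ball of radius $R\ge r_0$, the residual of an admissible $a$ has mean square at most $C(d)\delta^2+Cr_0^{-d}$. The last term accounts for the modification near $Z$. Since $\varphi$ and $\sigma$ are bounded, Step 2 applies on all these balls for large $L$.

We iterate (\ref{one}) from $R$ down to a radius in $[\theta r_0,r_0)$, which costs a factor $L^\eps$. Passing from there to $B_\rho$ costs $Cr_0^d\le L^\eps$; for $R<r_0$ only this last step is needed. Hence, for admissible $a$,
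\begin{equation}\label{dec}
\|\nabla u\|_{L^2(B_\rho(z))}\le L^{\eps}R^{-d/2}\|\nabla u\|_{L^2(B_R(z))}.
\end{equation}
This gives the first estimate in (\ref{reg}).

\step{Step 4. The Green function.} Let $\K f:=\nabla u$, where $u$ is periodic and $-\nabla\cdot a\nabla u=\nabla\cdot f$. The operator $\K$ is symmetric and bounded by $\lambda^{-1}$ on $L^2$. We claim that for admissible $a$ and for $f$ supported in $B_\rho(z')$,
\begin{equation}\label{green}
\|\K f\|_{L^2(B_\rho(z))}\le CL^{2\eps}(1+|z-z'|)^{-d}\|f\|_{L^2}.
\end{equation}
Let $R:=|z-z'|/3$. We may assume $R\ge\rho$. If $f'$ is supported in $B_R(z)$, then $\K f'$ is the gradient of an $a$-harmonic function in $B_R(z')$. So (\ref{dec}) and duality give
\[
\|\K f\|_{L^2(B_R(z))}\le CL^\eps R^{-d/2}\|f\|_{L^2}.
\]
A second use of (\ref{dec}), now in $B_R(z)$, proves (\ref{green}).

We have $E=e+\K(ae)$. Splitting $ae$ into unit cubes and summing (\ref{green}), we obtain $\|E\|_{L^2(B_\rho(z))}\le L^{3\eps}$. This completes i).

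\step{Step 5. Differences.} Let $\beta_i$ be the change of the coefficient field caused by the new value at $z_i$. It is supported in $B_\rho(z_i)$. As $Z$ is sparse, it does not depend on the other replacements. The fields $a+\sum_it_i\beta_i$, $t\in[0,1]^j$, are admissible, and the difference in (\ref{infl}) is the integral of $\partial_{t_1}\cdots\partial_{t_j}F$ over $[0,1]^j$. From
\[
\partial_{t_i}F=\fint E\cdot\beta_iE,\qquad\partial_{t_i}E=\K\beta_iE,\qquad\partial_{t_i}\K=\K\beta_i\K
\]
we get
\[
\partial_{t_1}\cdots\partial_{t_j}F=\sum_\pi\fint E\cdot\beta_{\pi(1)}\K\beta_{\pi(2)}\cdots\K\beta_{\pi(j)}E .
\]
Now (\ref{infl}) follows from Step 4.\qed

\subsection{Proof of Lemma \ref{L:comp} and Corollary \ref{C:bias}: Replacing one class at a time}
We have $F(\omega^x)=\sum_{S\subset Z}D_SF(\omega)$. Order $Z$, and group the subsets with at least $j$ elements according to the set $S$ of their first $j$ elements. Each group sums to $D_SF(\omega')$, where $\omega'$ carries the new values on the sites that come after $S$. By (\ref{infl}), the left side of (\ref{taylor}) is therefore at most
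\[
L^{-d+\eps}\,|Z|\,(C\ell^{-d}\ln L)^{j-1}.
\]
Since $|Z|=(L/\ell)^d$, this proves i).

For ii), we pass from the given law to $\la\cdot\ra_L$ by exchanging the law of one class at a time. All intermediate laws are locally exact, because a cube of side $2r_0$ meets each class at most once.

Consider the exchange of $Z$. Draw $\omega$ from the current law, and draw $x$ independently from either of the two laws on $Z$. The terms $D_SF(\omega)$ with $|S|<j$ have the same expectation in both cases. The remainder obeys (\ref{taylor}) if $\N(\omega)=0$. It is bounded by a power of $L$ in any case, so the event $\N(\omega)\neq0$ is negligible. Summing over the $\ell^d$ classes gives ii).

An $L$-periodic configuration is also $2L$-periodic, with the same $\bar a$. So $\la\cdot\ra_L$ is a law on $\Omega_{2L}$ to which ii) applies with $\ell=L$ and $j=2$. This gives $|\la F\ra_{2L}-\la F\ra_L|\le CL^{-d+2\eps}$. We sum over $L,2L,4L,\dots$ and use (\ref{qual}).\qed

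\subsection{Proof of Proposition \ref{P:bal}: Freezing the noise}
For a product measure $\mu=\bigotimes_z\mu_z$ on $\Omega_L$, let $F_h(\mu)$ and $\N(\mu)$ denote the expectations. We start from $\mu=\la\cdot\ra_L$ and maintain
\begin{equation}\label{keep}
\N(\mu)\le\beta:=4\exp(-\tfrac1C\ln^2L).
\end{equation}

\step{Step 1. Finitely many atoms.} By Richter's theorem \cite{Richter}, a probability measure can be replaced by one with at most $n+1$ atoms without changing the integrals of $n$ given integrable functions. The quantities $F_1(\mu),\dots,F_H(\mu),\N(\mu)$ are linear in each $\mu_z$. So we may replace the $\mu_z$, one after the other, by measures with at most $H+2$ atoms, and none of these quantities changes.

Call a site \emph{free} if $\mu_z$ has more than one atom. Let $N$ be the number of free sites, and let $\nu$ be the total number of atoms minus $L^d$. Then $\nu\le(H+1)N$.

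\step{Step 2. Removing one atom.} Let $s:=\lfloor\frac12(N/H)^{1/d}\rfloor$, and suppose that $s\ge2r_0$. Since $H(2s-1)^d<N$, a greedy choice yields a set $Z$ of $H+1$ free sites with mutual distance at least $s$. For each $z\in Z$ pick two atoms $x_z,x_z'$, and let
\[
\mu_z^t:=\mu_z+t_z(\delta_{x_z}-\delta_{x'_z}).
\]
The other marginals stay as they are. There is $\tau\in\mathbb R^Z\setminus\{0\}$ with
\begin{equation}\label{tan}
\sum_{z\in Z}\tau_z\,\partial_{t_z}F_h(\mu^t)\big|_{t=0}=0\qquad\text{for }h=1,\dots,H .
\end{equation}
The multiples $t$ of $\tau$ for which $\mu^t$ is a probability measure form a compact segment. It contains $0$ in its interior, and $|t_z|\le1$ on it. At each endpoint, an atom has disappeared.

Every indicator in $\N$ depends on at most one site of $Z$, so $\N(\mu^t)$ is affine in $t$. We move to an endpoint at which it is not larger than $\N(\mu)$. Then (\ref{keep}) holds along the way.

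The function $F_h(\mu^t)$ is affine in each $t_z$. For $z\ne z'$, its mixed derivative is the expectation of a difference $D_zD_{z'}F_h(\omega')$, where $\omega'$ agrees outside of $\{z,z'\}$ with a sample of $\mu^t$. By (\ref{infl}) and (\ref{keep}), this derivative is at most $2L^{-d+\eps}s^{-d}+C\beta$. Moreover $s^{-d}\le CH/N\le CH^2/\nu$. By (\ref{tan}) and Taylor's formula, the move changes each $F_h(\mu)$ by at most
\[
CH^4L^{-d+\eps}\nu^{-1}+CH^2\beta .
\]
We repeat this as long as $s\ge2r_0$. The integer $\nu\le(H+1)L^d$ decreases with every move. So the total change is at most $CH^4L^{-d+\eps}\ln L+CH^3L^d\beta$.

\step{Step 3. The last free sites.} At most $CHr_0^d$ free sites remain. We fix them one at a time, each to an atom for which $\N(\mu)$ does not increase. By (\ref{infl}) with $j=1$, each such move changes $F_h(\mu)$ by at most $L^{-d+\eps}+C\beta$. In the end $\mu$ is a Dirac mass at some $\omega$, which satisfies the claimed bound.

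\step{Step 4. The randomized procedure.} Let $\mathcal S$ be finite. Then Step 1 is not needed, and $\nu\le CN$. In Step 2, choose the endpoint at random so that $t$ has mean zero. In Step 3, draw the atom from $\mu_z$. Then $\N(\mu)$ is a nonnegative martingale, so by Doob's inequality (\ref{keep}) holds throughout with probability at least $\frac34$. It never has to be evaluated.

In (\ref{tan}), replace each derivative by an empirical mean over $L^{4d+1}$ samples of $\mu$. By Hoeffding's inequality, with probability at least $\frac34$ all these means are accurate up to $L^{-2d}$. There are at most $CL^d$ moves, so this adds an error of at most $CHL^{-d}$.\qed

\subsection{Proof of Lemma \ref{L:few}: Few materials control all}
By Jackson's theorem, every $A\in\M_\lambda$ can be written as $\id-A=\sum_{j\ge0}b_j$, where $b_j$ is a matrix-valued polynomial of degree at most $2^j$ and $\|b_j\|_\infty\le C2^{-jm}$. We fix such a decomposition for each $A$, and view the coefficients of the $b_j$ as bounded functions on $\M_\lambda$. For $j\ge1$, the polynomial $b_j$ has at most $(d^24^k)^j$ coefficients.

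For complex $|\zeta|\le2^{m/2}$, set
\[
b(\zeta):=\sum_{j\le j_0}b_j+\sum_{j>j_0}\zeta^jb_j .
\]
We choose $j_0=j_0(d,k,m,\lambda)$ so large that $\|b(\zeta)\|_\infty\le1-\frac\lambda2$. Insert $b(\zeta)$ into (\ref{neu}). The $n$-th term is holomorphic in $\zeta$ and bounded by $(1-\frac\lambda2)^n$.

We keep the terms with $n\le C\ln L$. In each of them we keep the Taylor polynomial in $\zeta$ of order $J:=\lceil\frac{2d}m\log_2L\rceil$, and we set $\zeta=1$. By Cauchy's estimates, this approximates $F(\omega;A)$ up to $CL^{-d}$, uniformly in $\omega$ and $A$.

The approximation is a linear combination of products of two monomials. The first has degree at most $C\ln L$ in the coefficients of $b_0,\dots,b_{j_0}$; there are at most $(\ln L)^C$ of these. The second is a product of one coefficient each of $b_{j_1},\dots,b_{j_p}$, where $j_i\ge1$ and $j_1+\dots+j_p\le J$; there are at most $(2d^24^k)^J$ of these.

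Let $V$ be the span of these products, as functions on $\M_\lambda$. It depends neither on $\omega$ nor on $e$, and $H_0:=\dim V\le(\ln L)^CL^{C_0/m}$. The function $A\mapsto F(\omega;A)-\la F(\cdot;A)\ra_L$ is within $CL^{-d}$ of $V$.

Finally, let $(v_j)$ be a basis of $V$. Choose $A_1,\dots,A_{H_0}$ such that $|\det(v_j(A_i))|$ is at least half of its supremum. Cramer's rule gives $\sup|v|\le2H_0\max_i|v(A_i)|$ for all $v\in V$, and the lemma follows.\qed

\subsection{Proof of Proposition \ref{P:walsh}: A Meyers estimate for Walsh coefficients}
The noise on $\T_r$ consists of finitely many uniform variables $u_i$. In one variable, let $\mathbb E_j$ be the average over dyadic intervals of length $2^{-j}$. Set $P_0:=\mathbb E_0$ and $P_j:=\mathbb E_j-\mathbb E_{j-1}$. For a multi-index $\mathbf j=(j_i)_i$, let $P_{\mathbf j}$ be the product of these projections, and $|\mathbf j|:=\sum_ij_i$.

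The range of $P_{\mathbf j}$ is spanned by at most $2^{|\mathbf j|}$ Walsh functions. So H\"older's inequality gives
\begin{equation}\label{block}
\sum_\chi|\la F\chi\ra_r|^p\le\sum_{\mathbf j}2^{(1-\frac p2)|\mathbf j|}\la|P_{\mathbf j}F|^2\ra_r^{p/2}.
\end{equation}
For random vector fields $f$ on $[0,r)^d$ we thus introduce
\[
\|f\|_p^p:=\fint dx\sum_{\mathbf j}2^{|\mathbf j|}\Big(2^{-|\mathbf j|}\la|P_{\mathbf j}f(x)|^2\ra_r\Big)^{p/2}.
\]
This is a scale of Hilbert-valued $L^p$-norms with respect to a fixed measure, so the Riesz--Thorin theorem applies. For $p=2$ it is the usual $L^2$-norm in $(x,\omega)$.

\step{Step 1. Multiplication by $b$.} Fix $x$ and one variable $u_i$, and let $j'>j$. A function $f$ in the range of $P_j$ is constant on dyadic intervals of length $2^{-j}$. Therefore
\[
P_{j'}(bf)=P_{j'}\big((b-\mathbb E_{j'-1}b)f\big).
\]
By Assumption \ref{A2}, and since $A$ is Lipschitz, $b$ has bounded variation in $u_i$. Summing the squared oscillations of $b$ over dyadic intervals of length $2^{1-j'}$ gives $\mathbb E_j|b-\mathbb E_{j'-1}b|^2\le C2^{j-j'}$. Hence $P_{j'}bP_j$ has norm at most $C2^{-|j-j'|/2}$ on $L^2(\la\cdot\ra_r)$. The case $j'<j$ follows by taking adjoints.

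The matrix $b(x)$ depends on at most $w$ variables, where $w$ is independent of $r$. Thus $P_{\mathbf j'}b(x)P_{\mathbf j}$ vanishes unless $\mathbf j$ and $\mathbf j'$ agree in all other variables. Applying the previous bound in a variable where they differ most, we see that its norm is at most $C2^{-|\mathbf j-\mathbf j'|/(2w)}$, where $|\mathbf j-\mathbf j'|=\sum_i|j_i-j'_i|$.

Fix $p_0\in(1,2)$ with $\frac1{p_0}-\frac12<\frac1{2w}$. By Schur's test, multiplication by $b$ is bounded for $\|\cdot\|_{p_0}$, uniformly in $r$.

\step{Step 2. Interpolation.} The projection $\Pi$ acts on $x$ only and commutes with $P_{\mathbf j}$. By the Calder\'on--Zygmund estimate for Hilbert-valued functions, it is bounded for $\|\cdot\|_{p_0}$, uniformly in $r$.

So $\Pi b$ has norm at most $C$ for $p=p_0$, and at most $1-\lambda$ for $p=2$. By interpolation, its norm is at most $1-\frac\lambda2$ for some $p<2$ that does not depend on $r$. Since $\|e\|_p=1$, the series $E=\sum_n(\Pi b)^ne$ gives $\|bE\|_p\le C$. Finally $F=1-\fint e\cdot bE$, so Jensen's inequality bounds the right side of (\ref{block}).\qed

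\subsection{Proof of Proposition \ref{P:rem}: The nonlocal remainder}
Write $G:=F-F_{\rm loc}$. Let $a^Q$ and $E^Q$ be the coefficient and the field of the $r$-periodic extension of $\omega|_Q$. Then $a^Q=a$ in $Q$, except in a boundary layer of width $\rho$.

We apply Proposition \ref{P:infl} on the cell of side $L$ and on all the cells of side $r$. Since $r\ge L^\eta$, the event that one of the functions $\N$ is nonzero has a probability that is smaller than any power of $L$. All quantities below are bounded by a power of $L$, so we may discard this event. As before, $c$ is an absolute constant.

\step{Step 1. Reduction to single sites.} We use the Efron--Stein inequality with respect to the independent classes. Given $\omega$, resample a class $Z$ by an independent copy $x$. Each cube $Q$ contains at most one site of $Z$, so all mixed differences of $F_{\rm loc}$ in $Z$ vanish. By (\ref{taylor}) with $j=2$,
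\[
\Big|G(\omega^x)-G(\omega)-\sum_{z\in Z}D_zG(\omega)\Big|\le L^{2\eps}\ell^{-2d}.
\]
Given $\omega$, the terms of the sum are pairwise independent. Summing over the $\ell^d$ classes, we obtain
\begin{equation}\label{es}
{\rm Var}\,G\le2\sum_{z\in\T_L}\la|D_zG|^2\ra+CL^{4\eps}\ell^{-3d},
\end{equation}
where the expectation is over $\omega$ and the new value.

\step{Step 2. Single sites.} By (\ref{infl}), we always have $|D_zG|\le2L^{-d+\eps}$. Let $s:=\sqrt r$, and let $z\in Q$ have distance at least $s+2\rho$ from $\partial Q$. This excludes a fraction $Cr^{-1/2}$ of the sites.

Mark the fields after the replacement at $z$ by a prime. The replacement changes $a$ and $a^Q$ by the same $\beta$, so (\ref{diff}) gives
\[
D_zG=L^{-d}\int_{B_\rho(z)}\big(E\cdot\beta E'-E^Q\cdot\beta E^{Q\prime}\big).
\]
In $B_s(z)$, the differences $E-E^Q$ and $E'-E^{Q\prime}$ are gradients of harmonic functions, for $a$ and $a+\beta$ respectively. By the energy estimate and (\ref{reg}), the fields $E'-E$ and $E^{Q\prime}-E^Q$ have squared $L^2$-norm at most $CL^\eps$ on their period cells. Both estimates in (\ref{reg}) now yield
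\[
|D_zG|^2\le L^{-2d+c\eps}\Big(\fint_{B_s(z)}|E-E^Q|^2+s^{-d}\Big).
\]
Summing over all sites,
\begin{equation}\label{sum}
\sum_z|D_zG|^2\le CL^{-d+c\eps}\Big(L^{-d}\sum_Q\int_Q|E-E^Q|^2+r^{-1/2}\Big).
\end{equation}

\step{Step 3. Comparison of the fields.} Let $q:=\ah e$. For a cube $U$, set
\[
\mathcal J(U):=\min_{\phi\in H^1_0(U)}\fint_U(e+\nabla\phi)\cdot a(e+\nabla\phi)+\max_{v\in H^1(U)}\fint_U(2q\cdot\nabla v-\nabla v\cdot a\nabla v)-2q\cdot e .
\]
We use the following result of Armstrong and Smart \cite{AS}, in the form of \cite[Theorem 2.4]{AKM}. For a symmetric, uniformly elliptic, $\Z^d$-stationary field with a finite range of dependence, there is $\alpha_0>0$ such that $\la\mathcal J(U)\ra\le C|U|^{-\alpha_0}$ whenever $|U|\ge1$. (It is stated there for triadic cubes and unit range. The general case follows by rescaling and subadditivity.)

Let $Q^-$ be the cube $Q$ without a boundary layer of width $2\rho$. Let $E^D$ be equal to the minimizing field $e+\nabla\phi$ on each $Q^-$, and to $e$ elsewhere. It is a competitor in the variational problem for $E$. Since $\fint E=e$,
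\begin{align*}
\lambda\fint|E^D-E|^2&\le\fint E^D\cdot aE^D+\fint(2q\cdot E-E\cdot aE)-2q\cdot e\\
&\le\Big(\frac rL\Big)^d\sum_Q\mathcal J(Q^-)+\frac Cr .
\end{align*}
In the boundary layers we used $2q\cdot E-E\cdot aE\le\lambda^{-1}$. The same argument on the cell of side $r$ gives
\[
\lambda\fint_Q|E^D-E^Q|^2\le\mathcal J(Q^-)+\frac Cr .
\]
Under $\la\cdot\ra^\oplus_L$, the field $a|_{Q^-}$ has the same law as in the whole space. So the bracket in (\ref{sum}) has expectation at most $Cr^{-\alpha}$, with $\alpha:=\min\{d\alpha_0,\frac12\}$. Inserting this into (\ref{es}) and renaming $\eps$ completes the proof.\qed

\subsection{Proof of Proposition \ref{P:low}: Optimality of the exponent}
By (\ref{neu}) with $b=tg\,\id$, we have
\[
e\cdot\big(\bar a(\omega;A_t)-\ah(A_t)\big)e=\sum_{n\ge1}c_nt^n,\qquad|c_n|\le2,\qquad c_1=p-\fint g .
\]
Let $\eta$ be the supremum in the statement, and let $n_0:=\lceil2d\log_2L\rceil$. The partial sum of order $n_0$ is bounded by $\eta+2L^{-2d}$ on $[-\frac12,\frac12]$. Bernstein's inequality for its derivative at $t=0$ gives
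\[
|c_1|\le2n_0(\eta+2L^{-2d}).
\]
Since $L^d\fint g$ is an integer, $|c_1|\ge L^{-d}\,{\rm dist}(pL^d,\Z)$.\qed

\begin{thebibliography}{99}
\bibitem{AKM} S. Armstrong, T. Kuusi, J.-C. Mourrat, \emph{Quantitative stochastic homogenization and large-scale regularity}, Springer, 2019.
\bibitem{AS} S. Armstrong, C. Smart, Quantitative stochastic homogenization of convex integral functionals, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).
\bibitem{AL} M. Avellaneda, F.-H. Lin, Compactness methods in the theory of homogenization, \emph{Comm. Pure Appl. Math.} 40 (1987).
\bibitem{BF} J. Beck, T. Fiala, ``Integer-making'' theorems, \emph{Discrete Appl. Math.} 3 (1981).
\bibitem{BLL} X. Blanc, C. Le Bris, F. Legoll, Some variance reduction methods for numerical stochastic homogenization, arXiv:1509.02389.
\bibitem{CJOX} N. Clozeau, M. Josien, F. Otto, Q. Xu, Bias in the Representative Volume Element method: periodize the ensemble instead of its realizations, arXiv:2205.14214.
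\bibitem{CD} A. Cohen, R. DeVore, Kolmogorov widths under holomorphic mappings, \emph{IMA J. Numer. Anal.} 36 (2016).
\bibitem{CDS} A. Cohen, R. DeVore, C. Schwab, Analytic regularity and polynomial approximation of parametric and stochastic elliptic PDE's, \emph{Anal. Appl.} 9 (2011).
\bibitem{DT} J.-C. Deville, Y. Till\'e, Efficient balanced sampling: the cube method, \emph{Biometrika} 91 (2004).
\bibitem{DKS} J. Dick, F. Kuo, I. Sloan, High-dimensional integration: the quasi-Monte Carlo way, \emph{Acta Numer.} 22 (2013).
\bibitem{Fischer} J. Fischer, The choice of representative volumes in the approximation of effective properties of random materials, \emph{Arch. Ration. Mech. Anal.} 234 (2019).
\bibitem{GNO} A. Gloria, S. Neukamm, F. Otto, Quantification of ergodicity in stochastic homogenization: optimal bounds via spectral gap on Glauber dynamics, \emph{Invent. Math.} 199 (2015).
\bibitem{GO} A. Gloria, F. Otto, An optimal variance estimate in stochastic homogenization of discrete elliptic equations, \emph{Ann. Probab.} 39 (2011).
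\bibitem{Hill} R. Hill, Elastic properties of reinforced solids: some theoretical principles, \emph{J. Mech. Phys. Solids} 11 (1963).
\bibitem{JKO} V. Jikov, S. Kozlov, O. Oleinik, \emph{Homogenization of differential operators and integral functionals}, Springer, 1994.
\bibitem{LLM} C. Le Bris, F. Legoll, W. Minvielle, Special quasirandom structures: a selection approach for stochastic homogenization, \emph{Monte Carlo Methods Appl.} 22 (2016).
\bibitem{Meyers} N. Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963).
\bibitem{Mourrat} J.-C. Mourrat, Efficient methods for the estimation of homogenized coefficients, \emph{Found. Comput. Math.} 19 (2019).
\bibitem{Richter} H. Richter, Parameterfreie Absch\"atzung und Realisierung von Erwartungswerten, \emph{Bl. Dtsch. Ges. Versicherungsmath.} 3 (1957).
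\bibitem{SBB} J. Schr\"oder, D. Balzani, D. Brands, Approximation of random microstructures by periodic statistically similar representative volume elements based on lineal-path functions, \emph{Arch. Appl. Mech.} 81 (2011).
\bibitem{Tartar} L. Tartar, \emph{The general theory of homogenization}, Springer, 2009.
\bibitem{Zunger} A. Zunger, S.-H. Wei, L. Ferreira, J. Bernard, Special quasirandom structures, \emph{Phys. Rev. Lett.} 65 (1990).
\end{thebibliography}

\end{document}
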